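# Lifespan of 2D Compressible Couette Flow: Acoustic Breakdown and Potential Vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Near Couette flow, the compressible Euler equations have so far been understood only after linearization. We determine the order of the lifespan for the nonlinear isentropic system on $\mathbb R^2$. For every nonzero smooth compactly supported $U_0$, the solution with initial perturbation $\varepsilon U_0$ breaks down at a time comparable to $\varepsilon^{-2/5}$. This holds at any Mach number and needs no sign, symmetry or irrotationality assumption. For the lower bound, we use the linearized potential vorticity to reduce the system to a forced oscillator, and turn its wave action into a quasilinear energy. For the upper bound, we show that a longer-lived solution would violate the Hopf–Lax inequality for a limiting Burgers equation. We also prove that nonzero compactly supported perturbations of any size with nonnegative mass break down in finite time.

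## 1. Introduction

Consider the 2D isentropic Euler system
$$
\partial_t\varrho+\operatorname{div}(\varrho V)=0,\qquad \partial_tV+V\cdot\nabla V+\varrho^{\gamma-2}\nabla\varrho=0 .\tag{1.1}
$$
Here $\varrho>0$ is the density, $V$ is the velocity, and the pressure is $\varrho^\gamma/\gamma$ with $\gamma>1$. The background state is the Couette flow
$$
\varrho^*=1,\qquad V^*=(y,0).
$$
Any shear rate and sound speed can be scaled to these values, so our results hold at every Mach number. Write $\varrho=1+r$, $V=V^*+u$, $U=(r,u)$ and $D_0=\partial_t+y\partial_x$. The perturbation solves
$$
D_0r+\operatorname{div}(\varrho u)=0,\qquad D_0u+u_2e_1+u\cdot\nabla u+\nabla h(\varrho)=0,\qquad h(\varrho)=\frac{\varrho^{\gamma-1}-1}{\gamma-1}.\tag{1.2}
$$

In the coordinates $(x-ty,y)$ this system is symmetrizable hyperbolic. By the classical theory [Ma], smooth compactly supported data with positive density give a unique smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\int_0^{T^*}\|\nabla U\|_{L^\infty}dt=\infty$. We call $T^*$ the *lifespan*, and ask whether it is finite and how it depends on the size of the perturbation.

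### 1.1 Couette flow in a compressible fluid

For an incompressible fluid, small Gevrey perturbations of Couette flow converge to a shear flow. This was proved by Bedrossian and Masmoudi [BM], and by Ionescu and Jia [IJ] in a channel.

Compressibility changes the picture already at the linear level. Chagelishvili et al. [CTBM] observed that the shear converts vortices into sound. Antonelli, Dolce and Marcati [ADM] proved, on $\mathbb T\times\mathbb R$, that the acoustic part of a generic linearized solution grows like $t^{1/2}$. Li, Zhang and Zhao [LZZ] recently treated a class of monotone profiles, again linearly. The nonlinear stability theorems [HLX, LWZ, LWXZ] require viscosity and data that are small in terms of it. Without viscosity, the standard energy estimate gives only $T^*\gtrsim\log(1/\varepsilon)$ for data of size $\varepsilon$.

Near a fluid at rest, much more is known. Sideris [Si] and Rammaha [Ra] proved breakdown under sign conditions, and Alinhac [Al1] found the lifespan $\varepsilon^{-2}$ for rotationally invariant data in 2D. Shocks have been constructed in [Ch, LS, BSV]. These theorems do not cover small perturbations of an order-one shear over long times.

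For sheared sound waves in astrophysical discs, Goodman and Rafikov [GR] formally derived a Burgers equation and a breaking law with exponent $2/5$; see also [HP]. We know of no earlier proof of such a law.

### 1.2 Main results

#### 1.2.1 Lifespan of small perturbations

Two features of the system determine the answer.

**A forced oscillator.** The term $u_2e_1$ couples the longitudinal and transverse velocities with a coefficient that does not decay. Yao [Y] met a similar obstruction for stratified Couette flow. The remedy there is to treat the linearized potential vorticity (PV) as an external force, and then to symmetrize the remaining wave system with weights and a cross term. We follow this scheme. Here the linearized PV is
$$
K=r+\operatorname{curl}u,\qquad D_0K+\operatorname{div}(Ku)=0,\tag{1.3}
$$
and the second identity holds for the *nonlinear* system. For the linearized system one obtains
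$$
D_0^2u_1-\Delta u_1=\partial_yK,\qquad D_0K=0.
$$
The linear reduction is known [CTBM, ADM]. Our task is to make it survive the quasilinear terms.

**Steepening.** The sound waves have amplitude $\varepsilon t^{1/2}$ and frequency $t$. Their accumulated steepening is therefore $\varepsilon t^{5/2}$.

Below, $U^{\rm lin}$ is the linearized solution with datum $U_0$, and Sobolev norms are taken in the coordinates $(x-ty,y)$.

**Theorem 1.1 (Lifespan).** *Let $U_0\in C_c^\infty(\mathbb R^2;\mathbb R^3)$ be supported in the ball $B_R$. Let $T_\varepsilon$ be the lifespan of the solution of (1.2) with datum $\varepsilon U_0$.*

- ***Existence.*** *For each integer $s\ge3$ there are $c_s,C_s>0$, depending only on $s,\gamma,R$ and $\|U_0\|_{H^{s+1}}$, with the following property. If $1\le T\le c_s\varepsilon^{-2/5}$, then $T_\varepsilon>T$ and*
$$
\sup_{t\le T}\|U\|_{H^s}\le C_s\varepsilon T^{1/2},\qquad \sup_{t\le T}\|U-\varepsilon U^{\rm lin}\|_{L^2}\le C_s\varepsilon^2T^3.\tag{1.4}
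$$
- ***Breakdown.*** *If $U_0\ne0$, then*
$$
0<\liminf_{\varepsilon\to0}\varepsilon^{2/5}T_\varepsilon\le\limsup_{\varepsilon\to0}\varepsilon^{2/5}T_\varepsilon<\infty .
$$

**Remark.** The theorem includes divergence-free perturbations with constant density. These are globally smooth in the incompressible model.

**Remark.** We do not prove that $\varepsilon^{2/5}T_\varepsilon$ converges. We also do not describe the singularity beyond the blow-up of the gradient.

#### 1.2.2 Perturbations of arbitrary size

The second result needs no smallness, and it also covers the domain of [BM, ADM].

**Theorem 1.2.** *Consider (1.2) on $\mathbb R^2$ or on $(\mathbb R/L\mathbb Z)\times\mathbb R$. Take smooth compactly supported data with $1+r_0>0$ and $\int r_0\ge0$. If $T^*=\infty$, then $r=u_2=0$ and $u_1=u_1(y)$. In particular, on $\mathbb R^2$ the perturbation is zero.*

### 1.3 Notation

**Moving coordinates.** Put $X=x-ty$, $Y=y$ and $\nabla_L=(\partial_X,\partial_Y-t\partial_X)$. The variables dual to $(X,Y)$ are $(k,\eta)$, and
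$$
\xi=(k,\xi_2)=(k,\eta-kt),\qquad p=|\xi|^2 .
$$
With $\langle t\rangle=\sqrt{1+t^2}$, the frame of the upward sound wave is
$$
\ell=\langle t\rangle,\qquad \Theta=\int_0^t\ell,\qquad \theta=-X-\Theta,\qquad z=Y-\ell .
$$
The coordinates $(\theta,z)$ and $(X,Y)$ give the same Sobolev norms.

**Conservative form.** With $m=\varrho u$ and $\Pi=(\varrho^\gamma-1)/\gamma-r\ge0$, system (1.2) reads
$$
D_0r+\operatorname{div}m=0,\qquad D_0m+m_2e_1+\nabla r+\operatorname{div}(\varrho u\otimes u+\Pi I)=0.\tag{1.5}
$$
Let $\gamma_*=\min(\gamma,2)$ and $\vartheta=\frac12+\frac1{2\gamma_*}<1$. Since $|r|\lesssim\Pi^{1/2}+\Pi^{1/\gamma_*}$, every real $v$ satisfies
$$
|r|+\varrho|v|\lesssim(\Pi+\varrho v^2)^{1/2}+(\Pi+\varrho v^2)^{\vartheta}.\tag{1.6}
$$

**Finite speed of propagation.** For every $(k,\eta)\neq0$, the support of $U(t)$ lies in the half-plane
$$
\xi(t)\cdot(x,y)\le R|\xi(0)|+\int_0^t|\xi| .\tag{1.7}
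$$
Indeed, its boundary is characteristic for the linear part of (1.2), and the other terms are $O(|U||\nabla U|)$. The $L^2$ estimate on the complement and Gronwall's inequality then give (1.7). Taking $(k,\eta)=(-1,\pm2)$ and $(0,1)$ shows that, for all $t$, the support lies in a fixed wedge
$$
\mathcal W=\{\theta+2|z|\le C_{\mathcal W},\ z\le R\}.
$$

### 1.4 Main difficulties and proof strategy

The lower bound needs the linear growth $t^{1/2}$ with no loss in the exponent, inside a quasilinear estimate. In Section 2 we use $K$ to build a conserved quadratic form. It equals a scalar multiple of the standard energy up to an error that gains one derivative. In Section 3 the scalar part is handled by symmetry and the error by this gain.

For the upper bound, the convexity method of [Si, Ra] detects only waves that are compressive at their leading edge, whereas a general wave may steepen in its interior. In Section 4 we suppose that the solution lives much longer than $\varepsilon^{-2/5}$, and study its limit in the frame $(\theta,z)$.

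1. Ahead of a suitable moving boundary, the limit is the classical solution of the Burgers equation. Here we use a ghost weight, as in [Al2].
2. Behind this boundary we have no pointwise control. Convex test functions still show that the primitive of the limit is a supersolution of a Hamilton–Jacobi equation.
3. A characteristic crosses the location of the Burgers shock before it focuses. At such a point the first two statements contradict each other.

Theorem 1.2 is proved in Section 5, and a commutator estimate in the Appendix.

## 2. Linear analysis

In Fourier variables, the linearized system for $F=(r,u_1,u_2)$ is
$$
\dot r=-i(ku_1+\xi_2u_2),\qquad \dot u_1=-ikr-u_2,\qquad \dot u_2=-i\xi_2r .\tag{2.1}
$$
It conserves $K=K[F]=r+iku_2-i\xi_2u_1$. Put $A=-ikr-u_2$ and $B=r+iku_2$. Then
$$
\dot u_1=A,\qquad B=K+i\xi_2u_1,\qquad \ddot u_1+pu_1=i\xi_2K,\qquad |A|^2+|B|^2=\langle k\rangle^2(|r|^2+|u_2|^2).\tag{2.2}
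$$

### 2.1 Wave action

Fix $T\ge1$. For $0\le t\le T$ and $k\ne0$, define
$$
\lambda=\Big(1+k^2+\frac{\eta^2}{T^2}\Big)^{1/2},\qquad \omega=(p+|k|+T^{-2})^{1/2},\qquad \mu^2=1+|k|^{-1/2},\qquad b^2=\frac{T\lambda\omega}{\langle\omega\rangle^2}.
$$
These weights satisfy
$$
T^{-1}\le\omega\lesssim T\lambda,\qquad \lambda\lesssim\langle\omega\rangle,\qquad 1\lesssim b^2\lesssim T,\qquad |\dot b|\lesssim b .\tag{2.3}
$$
The wave action and the full norm are
$$
W_t(F)=\frac{T\lambda}{\omega}\Big(|r|^2+|u_2|^2+\frac{\omega^2}{\langle\omega\rangle^2}|u_1|^2\Big),\qquad |F|_t^2=W_t(F)+T\mu^2|K|^2 .
$$
Note that $0\le W_t(F)-b^2|F|^2\le\langle\omega\rangle^{-2}W_t(F)$.

**Lemma 2.1.** *Solutions of (2.1) on $[0,T]$ satisfy, with universal constants,*
$$
|F(t)|_t\approx|F(0)|_0,\qquad |W_t(F(t))-W_0(F(0))|\lesssim\lambda^{-1}|F(t)|_t^2 .
$$

*Proof.* Let $\omega_*=|k|^{1/2}+T^{-1}$ and let $C_0$ be large. The times at which $|\xi|\le C_0\omega_*$ form an interval, which we call the turning zone.

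*Inside the turning zone.* Here $\omega\approx\omega_*\lesssim1$ and $\lambda\approx1$. The length of the zone is at most $\min(T,2C_0\omega_*/|k|)\lesssim1/\omega_*$. Since $|k|\le\omega_*^2$, the system for $(r,\omega_*u_1,u_2)$ has coefficients $O(\omega_*)$. Hence $W_t$ changes by a bounded factor.

*Outside the turning zone.* Here $\omega\approx|\xi|$. Let $E=|A|^2+|B|^2+k^2|u_1|^2$. Then $|\xi||u_1|\lesssim E^{1/2}+|K|$, and (2.2) gives
$$
\dot E=\dot p|u_1|^2+O(|k||K||u_1|),\qquad E-\frac d{dt}\operatorname{Re}(\bar u_1A)=2p|u_1|^2+O\big(|K|(E^{1/2}+|K|)\big).\tag{2.4}
$$
Define the action with a cross term,
$$
\widetilde W=\frac{T\lambda}{\langle k\rangle^2|\xi|}\Big(E+\frac{\dot p}{2p}\operatorname{Re}(\bar u_1A)\Big).
$$

We first compare it with $W_t$. We have
$$
W_t=\frac{T\lambda}{\omega\langle k\rangle^2}\Big(E+\frac{\omega^2-k^2}{\langle\omega\rangle^2}|u_1|^2\Big),\qquad \frac\lambda\omega\lesssim\mu^2 .
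$$
The cross term is $O(|k|p^{-1}(E+|K|^2))$, and $|k|/p\le C_0^{-2}$. Also $(|k|+T^{-2})/p\lesssim\lambda^{-1}$. Therefore
$$
\widetilde W+T\mu^2|K|^2\approx|F|_t^2,\qquad |\widetilde W-W_t|\lesssim\lambda^{-1}|F|_t^2 .\tag{2.5}
$$

By (2.4), the leading terms in the derivative of $\widetilde W$ cancel. Using $|\frac d{dt}(\dot p\,p^{-3/2})|\lesssim k^2p^{-3/2}$, we obtain
$$
\Big|\frac{d\widetilde W}{dt}\Big|\lesssim\beta\,|F|_t^2,\qquad \beta=\frac{k^2}{\omega^3}+\frac{\lambda^{1/2}|k|}{\langle k\rangle\mu\,\omega^{3/2}} .
$$

We claim that $\int_0^T\beta\,dt\lesssim\lambda^{-1}$. If $|\eta|\le2T\langle k\rangle$, then $\lambda\approx\langle k\rangle$. Integrating in $\xi_2$ over $\mathbb R$ gives
$$
\int\frac{k^2}{\omega^3}dt\lesssim\frac1{\langle k\rangle},\qquad \int\frac{|k|}{\omega^{3/2}}dt\lesssim(k^2+|k|)^{-1/4}\lesssim\frac{\mu}{\langle k\rangle^{1/2}},
$$
which proves the claim. If $|\eta|>2T\langle k\rangle$, then $\omega\approx T\lambda$ on $[0,T]$ and the claim is immediate.

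Gronwall's inequality and (2.5) now give the first assertion. The second follows from the first when $\lambda\lesssim1$. For large $\lambda$ the turning zone is empty, and it follows from (2.5) and the claim. ∎

Let $\mathcal S(t)$ be the propagator of (2.1), and set $Q_t(F)=W_0(\mathcal S(t)^{-1}F)$. This Hermitian form is conserved by (2.1). Lemma 2.1 and polarization give
$$
Q_t(F)+T\mu^2|K[F]|^2\approx|F|_t^2,\qquad |Q_t(F,G)-b^2F\cdot\bar G|\lesssim\lambda^{-1}|F|_t|G|_t .\tag{2.6}
$$

Write $\|f\|_t^2=\int|\hat f|_t^2\,dk\,d\eta$, so that $\|f\|_{L^2}\lesssim\|bf\|_{L^2}\le\|f\|_t$. The functions $|k|^{-1/2}$ and $|(k,\eta)|^{-1}$ are locally integrable. Hence, for $f$ and $g$ supported in $B_{R+1}$,
$$
\|\mu g\|_{L^2}\lesssim\|g\|_{L^2},\qquad \|f\|_0\lesssim T^{1/2}\|f\|_{H^1}.\tag{2.7}
$$
In particular, $\|U^{\rm lin}(t)\|_{L^2}\lesssim\langle t\rangle^{1/2}$.

### 2.2 Every perturbation radiates

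The system is invariant under the reflection $(r,u)(x,y)\mapsto(r,-u)(-x,-y)$.

**Lemma 2.2.** *As $t\to\infty$, the function $\frac12t^{-1/2}(r^{\rm lin}+u_2^{\rm lin})$ converges weakly in $L^2(d\theta\,dz)$ to a limit $a_\infty$. If $U_0\ne0$, then $a_\infty\ne0$ for $U_0$ or for its reflection.*

*Proof.* Fix $k\ne0$. The function $u_1-i\xi_2K/p$ solves the oscillator equation with a source $O(t^{-3})$. Put $\varphi=k\Theta-\eta\ell$. Then $\operatorname{sgn}(k)\int_0^t\sqrt p-\varphi$ converges as $t\to\infty$. The Liouville–Green approximation [Ol, Ch. 6] gives
$$
u_1=t^{-1/2}\big(c_+e^{i\varphi}+c_-e^{-i\varphi}+o(1)\big),\qquad \dot u_1=ikt^{1/2}\big(c_+e^{i\varphi}-c_-e^{-i\varphi}+o(1)\big).
$$
For given $K$, the pair $c_\pm$ determines the solution. Moreover,
$$
(1+ik)(r+u_2)=B-A=-2ikt^{1/2}\big(c_+e^{i\varphi}+o(1)\big).
$$
Passing to the frame $(\theta,z)$ multiplies the Fourier transform by $e^{-i\varphi}$. Together with the $L^2$ bound, this proves weak convergence, and $a_\infty=0$ if and only if $c_+\equiv0$. The reflection exchanges the roles of $c_+$ and $c_-$.

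Suppose that $c_+\equiv c_-\equiv0$. Then $\hat u_1(t,k,\eta)=\hat K(k,\eta)\,\mathcal B(k,\eta-kt)$, where $\mathcal B(k,\cdot)$ is the unique solution with $c_\pm=0$ of
$$
k^2\partial_\zeta^2\mathcal B+(k^2+\zeta^2)\mathcal B=i\zeta .\tag{2.8}
$$
If $\hat K\equiv0$, then (2.2) gives $U_0=0$.

Otherwise $\mathcal B=\hat u_1(0)/\hat K$ is meromorphic on $\mathbb C^2$, because $U_0$ has compact support. Near $(0,\zeta_*)$, for a generic $\zeta_*>0$, it then has a convergent expansion $\sum_{n\ge-n_0}k^n\mathcal B_n(\zeta)$. By (2.8), $\mathcal B_n=0$ for $n<0$, and
$$
\mathcal B_0=i/\zeta,\qquad \mathcal B_{2n+2}=-\zeta^{-2}(\mathcal B_{2n}''+\mathcal B_{2n}).
$$
Thus $(-1)^n\mathcal B_{2n}/i$ is a polynomial in $1/\zeta$ with nonnegative coefficients. Its coefficient of $\zeta^{-4n-1}$ is at least $(2n)!$. The series diverges, a contradiction. ∎

## 3. Existence up to time $\varepsilon^{-2/5}$

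We work in the coordinates $(X,Y)$. We use $u\cdot\nabla u=\frac12\nabla|u|^2+(\operatorname{curl}u)u^\perp$ and replace $\operatorname{curl}u$ by $K-r$. The vortex force then becomes semilinear:
$$
\partial_tU+\mathcal EU+(0,u_2,0)=\mathcal N:=-\mathcal E\mathcal F(U)+(0,(r-K)u^\perp).\tag{3.1}
$$
Here
$$
\mathcal E(g_0,g')=(\operatorname{div}_Lg',\nabla_Lg_0),\qquad \mathcal F(U)=\big(\tfrac12|u|^2+h(1+r)-r,\ ru\big).
$$
The operator $\mathcal E$ is skew-adjoint, and the Jacobian $\mathbf a=\mathcal F'(U)$ is symmetric. By (1.3), $K[\mathcal N]=-\operatorname{div}_L(Ku)$.

Let $\partial^j$ denote derivatives in $(X,Y)$, and put
$$
\mathfrak n(t)^2=\sum_{|j|\le s}\|\partial^jU\|_t^2\gtrsim\|U\|_{H^s}^2+T\|K\|_{H^s}^2 .
$$
By (2.7), $\mathfrak n(0)\lesssim\varepsilon T^{1/2}$. We make the bootstrap assumption
$$
\mathfrak n\le\Lambda\varepsilon T^{1/2}\ \text{ on }[0,t_*]\subset[0,T],\qquad \Lambda\varepsilon T^{5/2}\le\delta_0,
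$$
with $\Lambda$ large and $\delta_0$ small. The implicit constants below do not depend on $\Lambda$.

### 3.1 The potential vorticity

The function $q=K/\varrho$ solves $\partial_tq+u\cdot\nabla_Lq=0$. The transporting field is $(u_1-tu_2,u_2)$, and its norm in $L^1(0,t_*;H^s)$ is $O(\delta_0)$. So $\|q\|_{H^s}\lesssim\varepsilon$, and $q$ remains supported in $B_{R+1}$. By (2.7),
$$
\sum_{|j|\le s}\|\mu\,\partial^jK\|_{L^2}\lesssim\varepsilon .\tag{3.2}
$$

### 3.2 The wave energy

Let $|j|\le s$, $f=\partial^jU$ and $g=bf$. We first show that
$$
\|\lambda^{-1}\partial^j\mathcal N\|_t\lesssim T\mathfrak n^2.\tag{3.3}
$$
By (2.3), $(T\lambda/\omega)^{1/2}(1+|\xi|)\lesssim T\lambda$. So the $W_t$ part of the norm is bounded by
$$
CT\big(\|\mathcal F(U)\|_{H^s}+\|(r-K)u\|_{H^s}\big).
$$
The PV part is bounded by $CT^{3/2}\|Ku\|_{H^s}$, using $|\xi|\lesssim T\lambda$ and (2.7). Both bounds are $O(T\mathfrak n^2)$.

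Next, $\partial^j\mathcal F(U)=\mathbf af+\mathcal R$ with $\|\mathcal R\|_{H^1}\lesssim\mathfrak n^2$. We have $b|\xi|\lesssim T\lambda$ and $b\lesssim T^{1/2}$. Together with Lemma A.1, this gives
$$
b\,\partial^j\mathcal N=-\mathcal E(\mathbf ag)+\mathcal G,\qquad \|\mathcal G\|_{L^2}\lesssim T\mathfrak n^2.\tag{3.4}
$$

The linear flow conserves $Q_t$. We normalize the Fourier transform to be unitary. Then (2.6), (3.3) and (3.4) yield
$$
\frac d{dt}\int Q_t(\hat f)=2\langle g,b\,\partial^j\mathcal N\rangle+O(T\mathfrak n^3)=2\langle\mathcal Eg,\mathbf ag\rangle+O(T\mathfrak n^3).
$$
On the other hand,
$$
\partial_tg+\mathcal E(g+\mathbf ag)=O_{L^2}(\mathfrak n+T\mathfrak n^2),\qquad \|\mathbf a\|_{L^\infty}\lesssim\mathfrak n,\qquad \|\partial_t\mathbf a\|_{L^\infty}\lesssim T\mathfrak n .
$$
Since $\langle\mathcal E(\mathbf ag),\mathbf ag\rangle=0$, it follows that
$$
\frac d{dt}\langle\mathbf ag,g\rangle=-2\langle\mathcal Eg,\mathbf ag\rangle+O(T\mathfrak n^3).
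$$

The terms that lose a derivative cancel in the sum. Summing over $j$ and using (2.6) and (3.2), we get
$$
\mathfrak n(t)^2\lesssim\varepsilon^2T+T^2\sup_{[0,t]}\mathfrak n^3\lesssim\varepsilon^2T+\delta_0\Lambda^2\varepsilon^2T .
$$
This improves the bootstrap assumption. Hence $T_\varepsilon>T$, and the first bound in (1.4) holds.

Finally, (3.3) for $|j|\le1$ gives $\|\mathcal N\|_t\lesssim\varepsilon^2T^2$. Duhamel's formula and Lemma 2.1 then give the second bound in (1.4). ∎

## 4. Breakdown at time $\varepsilon^{-2/5}$

From now on $T=\varepsilon^{-2/5}$. By Lemma 2.2 we may assume $a_\infty\ne0$. We suppose, for a contradiction, that
$$
T_\varepsilon/T\to\infty\quad\text{along a sequence }\varepsilon\to0,\tag{4.1}
$$
and we pass to subsequences freely. Constants may depend on $U_0$ and on the auxiliary functions chosen below, but not on $\varepsilon$.

### 4.1 The frame of the wave

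Let $\mathbf n=(-1,t)/\ell$ and $\mathbf e=(t,1)/\ell$. Components and derivatives along these vectors carry the subscripts $\parallel$ and $\perp$. In the coordinates $(t,\theta,z)$,
$$
\partial_\parallel=\ell\partial_\theta+\frac t\ell\partial_z,\qquad \partial_\perp=\ell^{-1}\partial_z,\qquad D_0=\partial_t-\partial_\parallel .
$$
Write $u=v\mathbf n+w\mathbf e$ and $\gamma_1=(\gamma-1)/2$. Define $c$ and $\sigma$ by $c=\varrho^{\gamma_1}=1+\gamma_1\sigma$. With $D=\partial_t+(v-1)\partial_\parallel+w\partial_\perp$, the unknown $\mathsf U=(\sigma,v,w)$ solves
$$
\begin{aligned}
&D\sigma+c(\partial_\parallel v+\partial_\perp w)=0,\\
&Dv+c\,\partial_\parallel\sigma=\frac t{\ell^2}v+\frac2{\ell^2}w,\\
&Dw+c\,\partial_\perp\sigma=-v-\frac t{\ell^2}w .
\end{aligned}\tag{4.2}
$$
We abbreviate this symmetric system as $\mathcal P_{\mathsf U}\mathsf U=0$, where
$$
\mathcal P_{\mathsf U}=\partial_t+\mathsf A_\parallel(\mathsf U)\partial_\parallel+\mathsf A_\perp(\mathsf U)\partial_\perp-\mathsf B .
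$$
Observe that $\mathsf A_\parallel(0)f\cdot f=-|f^\flat|^2$, where $f^\flat=(f_1-f_2,f_3)$.

**A local energy inequality.** Let $\mathcal D$ be $\mathbb R^2$ or a region $\{\theta>\Gamma(t,z)\}$. Suppose that $t\approx T$ and $\|\mathsf U\|_{C^1(\mathcal D)}\lesssim T^{-2}$. For $f$ with bounded support, integration by parts gives
$$
\frac d{dt}\int_{\mathcal D}e^\theta|f|^2+\frac\ell2\int_{\mathcal D}e^\theta|f^\flat|^2\le\frac CT\int_{\mathcal D}e^\theta|f|^2+2\int_{\mathcal D}e^\theta f\cdot\mathcal P_{\mathsf U}f,\tag{4.3}
$$
provided the boundary term is nonpositive. The order-one coupling has been absorbed through $2|f_2f_3|\le\frac\ell4f_3^2+\frac4\ell f_2^2$.

The largest eigenvalue of $\zeta_1\mathsf A_\parallel+\zeta_2\mathsf A_\perp$ is $(v-1)\zeta_1+w\zeta_2+c|\zeta|$. If $\Gamma_z$ is bounded, the conormal to the boundary is $\zeta=(\ell+O(1),O(\ell^{-1}))$. So the boundary term is nonpositive when
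$$
\partial_t\Gamma\ge\ell(v+\gamma_1\sigma)+CT^{-2}.\tag{4.4}
$$

**The initial profile.** Let $\alpha=\varepsilon t^{1/2}$, and fix a small $\delta\le c_8$. By (1.4), $\|\mathsf U\|_{H^8}\lesssim T^{-2}$ on $[\delta T/2,\delta T]$. Apply (4.3) to $f=\mathsf U$ on $\mathbb R^2$. This gives a time $t_1$ in this interval with
$$
\int e^\theta|\mathsf U^\flat(t_1)|^2\lesssim T^{-6}.
$$
Hence, along a subsequence,
$$
\mathsf U(t_1)/\alpha\to(a_1,a_1,0)\quad\text{weakly in }H^8\text{ and strongly in }H^7_{\rm loc}.\tag{4.5}
$$
By (1.4) and Lemma 2.2, $\|a_1-a_\infty\|_{L^2}\le C\delta^{5/2}$, with $C$ independent of $\delta$. We fix $\delta$ so small that $a_1\ne0$.

The slow time is
$$
\tau=\frac{\gamma+1}5\,\varepsilon\,(t^{5/2}-t_1^{5/2}).
$$
For bounded $\tau\ge0$ we have $t\approx T$, $\alpha\approx T^{-2}$ and $\dot\tau=\frac{\gamma+1}2\alpha t\approx T^{-1}$.

### 4.2 The solution ahead of a moving boundary

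**Lemma 4.1.** *Let $\tilde a$ be a $C^5$ solution of $\partial_\tau\tilde a+\tilde a\,\partial_\theta\tilde a=0$ on $[0,\tau_*]\times\mathbb R^2$. Let $\Gamma(\tau,z)$ be $C^2$ and bounded below, and put $\mathcal D_\tau=\{\theta>\Gamma\}$. Assume that*

- *$\tilde a(0)=a_1$ in $\mathcal D_0$;*
- *in $\mathcal D_\tau$, the function $\tilde a$ vanishes outside a fixed bounded set;*
- *$\partial_\tau\Gamma>\tilde a$ on $\{\theta=\Gamma\}$.*

*Then $r/\alpha\to\tilde a$ uniformly for $0\le\tau\le\tau_*$ and $(\theta,z)\in\mathcal D_\tau$.*

*Proof.* Define
$$
\tilde{\mathsf U}=\alpha\Big(\tilde a,\ \tilde a,\ -\ell^{-1}\int_\theta^\infty\tilde a\,d\theta'\Big).
$$
The last component enforces $K=0$ to leading order. Both $\mathsf U$ and $\tilde{\mathsf U}$ are supported in a fixed bounded part of $\overline{\mathcal D_\tau}$, where $e^\theta\approx1$.

Insert $\tilde{\mathsf U}$ in (4.2). The residual $\mathsf R=\mathcal P_{\tilde{\mathsf U}}\tilde{\mathsf U}$ is $O(T^{-3})$ in $H^3(\mathcal D_\tau)$. The sum of its first two components is
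$$
\mathsf R_1+\mathsf R_2=\Big(2\dot\alpha-\frac\alpha t\Big)\tilde a+2\alpha\dot\tau\,(\partial_\tau\tilde a+\tilde a\,\partial_\theta\tilde a)+O(T^{-4})=O(T^{-4}).
$$

Let $\mathsf E=\mathsf U-\tilde{\mathsf U}$. By (4.5), $\|\mathsf E(t_1)\|_{H^3(\mathcal D_0)}=o(T^{-2})$. Suppose that $\|\mathsf E\|_{H^3(\mathcal D_\tau)}\le\kappa T^{-2}$. Then
$$
\ell(v+\gamma_1\sigma)=\dot\tau(\tilde a+O(\kappa))+O(T^{-2}),
$$
so (4.4) holds if $\kappa$ is small.

Apply (4.3) to $f=\partial^j_{\theta,z}\mathsf E$ for $|j|\le3$. The commutators and the term $(\mathcal P_{\mathsf U}-\mathcal P_{\tilde{\mathsf U}})\tilde{\mathsf U}$ are $O(T^{-1}\|\mathsf E\|_{H^3})$. The residual contributes at most
$$
C\big(T^{-3}\|f^\flat\|_{L^2}+T^{-4}\|f\|_{L^2}\big),
$$
and the first of these terms is absorbed by the damping in (4.3). The weighted $H^3$ energy $\mathcal H$ therefore satisfies $\dot{\mathcal H}\lesssim T^{-1}\mathcal H+T^{-7}$. Hence $\mathcal H=o(T^{-4})$ for $\tau\le\tau_*$, which closes the bootstrap. Since $r=\sigma+O(\sigma^2)$, the lemma follows. ∎

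### 4.3 Bounds behind the boundary

Let $\psi(\theta,z)$ be $C^2$ and vanish for $\theta$ sufficiently negative, locally uniformly in $z$. Put $\chi=\int_{-\infty}^\theta\psi_z\,d\theta'$, and define
$$
\Phi=\ell^{-3/2}\nabla_{x,y}\psi+\varpi\,\mathbf e,\qquad \varpi=2\ell^{-7/2}\psi-4\ell^{-9/2}\chi,\qquad \phi=\Phi_\parallel-\tfrac12\ell^{-5/2}\psi .
$$
The corrector $\varpi$ is the dual form of eliminating the transverse velocity by means of the PV.

Let $\psi''$ be the Hessian in $(\theta,z)$, and let $\mathbf p=(\ell v,u_2)=(u\cdot\nabla\theta,u\cdot\nabla z)$. Set
$$
J=\int(r\phi+m\cdot\Phi),\qquad I=\int\big(\varrho\,\psi''(\mathbf p,\mathbf p)+\ell^2\Pi\,\psi_{\theta\theta}\big).
$$
Write $[\psi]_1=|\psi|+|\chi|+|\nabla_{\theta,z}\psi|+|\nabla_{\theta,z}\chi|$ and $[\psi]_2=[\psi]_1+|\psi''|$.

**Lemma 4.2.** *For $1\le t<T_\varepsilon$,*
$$
J=\ell^{-1/2}\int\psi_\theta(r+m_\parallel)+O\Big(\int[\psi]_1\big(\ell^{-3/2}(|r|+|m_\parallel|)+\ell^{-5/2}|m_\perp|\big)\Big),\tag{4.6}
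$$
$$
\dot J=\ell^{-3/2}I+O\Big(\int[\psi]_2\big(\ell^{-5/2}|r|+\ell^{-1/2}\Pi\big)+[\psi]_1\big(\ell^{-7/2}\varrho|\mathbf p|+\ell^{-5/2}\varrho|\mathbf p|^2\big)\Big).\tag{4.7}
$$

*Proof.* We have $\Phi_\parallel=\ell^{-1/2}\psi_\theta+t\ell^{-5/2}\psi_z$ and $\Phi_\perp=\ell^{-5/2}\psi_z+\varpi$. This gives (4.6). By (1.5),
$$
\dot J=\int rE_0+m_\parallel E_\parallel+m_\perp E_\perp+(\varrho u\otimes u+\Pi I_2):\nabla\Phi,
$$
where $I_2$ is the identity matrix. With $\phi_1=\phi-\Phi_\parallel$, the coefficients are
$$
\begin{aligned}
E_0&=\partial_t\phi-\partial_\parallel\phi_1+\partial_\perp\Phi_\perp,\\
E_\parallel&=\partial_t\Phi_\parallel+\partial_\parallel\phi_1+t\ell^{-2}\Phi_\parallel-\Phi_\perp,\\
E_\perp&=\partial_t\Phi_\perp-\partial_\parallel\varpi+\partial_\perp\phi_1+2\ell^{-2}\Phi_\parallel-t\ell^{-2}\Phi_\perp .
\end{aligned}
$$

The coefficient of $\ell^{-3/2}\psi_\theta$ is $-\frac12+\frac12=0$ in $E_0$, and $-\frac12-\frac12+1=0$ in $E_\parallel$. In $E_\perp$, the coefficient of $\ell^{-5/2}\psi_\theta$ is $-2+2=0$, and that of $\ell^{-7/2}\psi_z$ is $-\frac52+2-\frac12+2-1=0$. Hence
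$$
|E_0|\lesssim\ell^{-5/2}[\psi]_2,\qquad |E_\parallel|\lesssim\ell^{-5/2}[\psi]_1,\qquad |E_\perp|\lesssim\ell^{-9/2}[\psi]_1 .
$$

The quadratic term equals
$$
\ell^{-3/2}\Big(\varrho\,\psi''(\mathbf p,\mathbf p)+\Pi\big(\ell^2\psi_{\theta\theta}+2t\psi_{\theta z}+\psi_{zz}\big)\Big)+\varrho w\,u\cdot\nabla\varpi+\Pi\,\partial_\perp\varpi .
$$
Finally, $|v|\le|\mathbf p|/\ell$, $|w|=|\ell u_2-tv|\lesssim\ell|\mathbf p|$ and $|u\cdot\nabla\varpi|\lesssim\ell^{-7/2}[\psi]_1|\mathbf p|$. These bounds give (4.7). ∎

The next lemma uses the full strength of (4.1).

**Lemma 4.3.** *For each $\tau_*>0$ and each bounded set $\mathcal K\subset\mathbb R^2$,*
$$
\int_0^{\tau_*}\!\!\int_{\mathcal K}(\varrho v^2+\Pi)\,d\theta\,dz\,d\tau\lesssim T^{-4},\qquad \int_0^{\tau_*}\!\!\int_{\mathcal K}\varrho u_2^2\,d\theta\,dz\,d\tau=o(T^{-2}).\tag{4.8}
$$

*Proof.* Let $d=(\theta+\langle z\rangle+L)_+$, and note that $\{d>0\}\cap\mathcal W$ is bounded. Take $\psi=\psi_0+\kappa d^3$. Here $\kappa>0$, and $\psi_0$ is smooth and convex with $d\ge1$ on $\mathcal W\cap\operatorname{supp}\psi_0$. On $\mathcal W$ we have
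$$
[\psi]_1\lesssim d^2,\qquad [\psi]_2\lesssim d,\qquad \psi''\gtrsim d^2I_2,\qquad \psi_{\theta\theta}\gtrsim d .
$$
Put $Z=I/\ell^2$. By (1.6) and Jensen's inequality,
$$
\int\big(d\,|r|+\ell^{-1}d^2\varrho|\mathbf p|\big)\lesssim Z^{1/2}+Z^\vartheta .
$$
For large $t$, Lemma 4.2 and Young's inequality therefore give
$$
|J|\lesssim\ell^{-1/2}(Z^{1/2}+Z^\vartheta),\qquad \dot J\ge\tfrac12\ell^{1/2}Z-C\ell^{-11/2}.
$$
Set $\tilde J=J-C\int_t^\infty\ell^{-11/2}$. Then $\frac d{dt}\tilde J\ge\frac12\ell^{1/2}Z$, and $\tilde J=J+o(\varepsilon)$ for $t\ge t_1$.

Let $t_*$ be the time corresponding to $\tau_*$. We claim that
$$
\limsup\tilde J(t_*)/\varepsilon\le0 .
$$
If not, then along a subsequence $H=T^{1/2}\tilde J$ satisfies $H(t_*)\gtrsim T^{-2}$, and
$$
\dot H\gtrsim T\min(H^2,H^{1/\vartheta})\qquad\text{for }t\ge t_* .
$$
Since $\vartheta<1$, the function $H$ becomes infinite within a time $O(T)$. This contradicts (4.1).

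By (4.5) and (4.6), $J(t_1)/\varepsilon\to2\int a_1\psi_\theta$. Integrating the inequality for $\tilde J$ from $t_1$ to $t_*$, we obtain
$$
\limsup\ T^2\int_0^{\tau_*}I\,d\tau\le C_*\Big|\int a_1\psi_\theta\Big|,\tag{4.9}
$$
where $C_*$ does not depend on $\psi$. Taking $\psi_0=0$ and $L$ large proves the first bound in (4.8).

For the second bound, take $\psi_0=G(\theta+Me^z+L')$ with $M\ge1$. Here $G$ is smooth and convex, $G=0$ on $(-\infty,0]$, and $G'=1$ on $[1,\infty)$. Choose $L'$ so that $\theta+L'\ge1$ on $\mathcal K$. Then
$$
\psi_0''(\mathbf p,\mathbf p)\ge Me^zu_2^2\quad\text{on }\mathcal K .
$$
Since $z\le R$ on $\mathcal W$, the set $\mathcal W\cap\operatorname{supp}\psi_0$ has area $O(M)$. So $|\int a_1\partial_\theta\psi_0|\lesssim M^{1/2}\|a_1\|_{L^2}$. Letting $\kappa\to0$ in (4.9), we find
$$
\limsup\ T^2\int_0^{\tau_*}\!\!\int_{\mathcal K}\varrho u_2^2\lesssim M^{-1/2}.
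$$
As $M$ is arbitrary, the lemma follows. ∎

### 4.4 The limit is a supersolution

Fix $\kappa>0$. On the set $\{|r|>\kappa\}$ we have $|r|+\varrho\lesssim\Pi$. By (4.8), the contribution of this set to $r/\alpha$ and $m_\parallel/\alpha$ tends to zero in $L^1_{\rm loc}(d\tau\,d\theta\,dz)$. On its complement both functions are bounded in $L^2_{\rm loc}$, and
$$
\varrho v^2+\Pi\ge(1-C\kappa)(m_\parallel^2+\gamma_1r^2).
$$
Along a subsequence, in the sense of distributions, we therefore have
$$
r/\alpha\to a,\qquad m_\parallel/\alpha\to a',\qquad (\varrho v^2+\Pi)/\alpha^2\to\mathfrak F .
$$
Here $a,a'\in L^2_{\rm loc}$ and $\mathfrak F$ is a measure. All three are supported in $\mathcal W$. Weak lower semicontinuity gives $\mathfrak F\ge a'^2+\gamma_1a^2$.

Since $w=\ell u_2-tv$, the bounds (4.8) also give $m_\perp\to0$ in $L^1_{\rm loc}$. Divide the mass equation
$$
\partial_tr+\partial_\parallel(m_\parallel-r)+\partial_\perp m_\perp=0
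$$
by $\alpha\ell$. As $\alpha\ell^2\approx1$, the limit is $\partial_\theta(a'-a)=0$. The support condition gives $a'=a$, so $\mathfrak F\ge\frac{\gamma+1}2a^2$.

Now use Lemma 4.2 with an arbitrary $\psi\in C_c^\infty$. By (4.6), $J/\varepsilon\to2\int a\psi_\theta$ as distributions in $\tau$. After division by $\varepsilon\dot\tau\approx T^{-7/2}$, the error in (4.7) is $O(T^{-1})$ in $L^1_{\rm loc}(d\tau)$. The terms of $I$ that contain $u_2$ vanish in the limit, by (4.8) and the Cauchy–Schwarz inequality. Hence
$$
\frac d{d\tau}\int a\,\psi_\theta=\frac1{\gamma+1}\int\mathfrak F\,\psi_{\theta\theta}.
$$
Using the support condition again, $P=\int_\theta^\infty a\,d\theta'$ satisfies $\partial_\tau P=\mathfrak F/(\gamma+1)\ge a^2/2$. Since $\partial_\theta P=-a$, every constant $c_0$ satisfies
$$
(\partial_\tau+c_0\partial_\theta)P\ge-\tfrac12c_0^2\tag{4.10}
$$
in the sense of distributions.

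### 4.5 End of the proof of Theorem 1.1

**Choice of a characteristic.** Pick $z_0$ with $a_1(\cdot,z_0)\not\equiv0$, and put $P_1(\theta)=\int_\theta^\infty a_1(\theta',z_0)\,d\theta'$. The function $a_1(\cdot,z_0)$ vanishes for large $\theta$ and tends to zero at $-\infty$. So $P_1''=-\partial_\theta a_1(\cdot,z_0)$ has a positive maximum.

By Sard's theorem, we may choose a regular value $m_0\in(0,\max P_1'')$ of $P_1''$. Let $\theta_0$ be the largest point at which $P_1''=m_0$. Then $P_1''<m_0$ to the right of $\theta_0$, and $P_1''>m_0$ on some interval $[\theta_0-d_0,\theta_0)$.

Put $a_0=a_1(\theta_0,z_0)$. By Taylor's formula, if $\tau_2<1/m_0$ is close enough to $1/m_0$, then
$$
P_1(\theta_0-d_0)>P_1(\theta_0)+a_0d_0+\frac{d_0^2}{2\tau_2}.\tag{4.11}
$$

**The value of $P$ at its endpoint.** Choose $\kappa>0$ so that $-\partial_\theta a_1<1/\tau_2$ for $\theta\ge\theta_0-2\kappa$ and $|z-z_0|\le2\kappa$. Set
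$$
\tilde a_1=\chi_0(z)\,a_1(\varsigma(\theta),z).
$$
The smooth cutoff $\chi_0$ takes values in $[0,1]$, equals $1$ for $|z-z_0|\le\kappa$, and vanishes for $|z-z_0|\ge2\kappa$. The smooth function $\varsigma\ge\theta_0-2\kappa$ satisfies $0\le\varsigma'\le1$, and $\varsigma(\theta)=\theta$ for $\theta\ge\theta_0-\kappa$.

Then $\sup(-\partial_\theta\tilde a_1)<1/\tau_2$. So the Burgers solution $\tilde a$ with datum $\tilde a_1$ is $C^5$ on $[0,\tau_2]$. Define
$$
\Gamma_0=\theta_0-\kappa+\frac{\kappa\tau}{2\tau_2}+L(z-z_0)^2,\qquad \Gamma=\Gamma_0+\tau\,\tilde a_1(\Gamma_0,z).
$$
Take $L$ so large that $\Gamma_0$ lies ahead of the supports of $a_1$ and $\tilde a_1$ when $|z-z_0|\ge\kappa$. Then $\tilde a_1=a_1$ in $\mathcal D_0$. On the boundary,
$$
\partial_\tau\Gamma-\tilde a=\frac\kappa{2\tau_2}\big(1+\tau\,\partial_\theta\tilde a_1\big)>0 .
$$

Lemma 4.1 gives $a=\tilde a$ ahead of $\Gamma$. This region contains the characteristic $\theta=\theta_0+a_0\tau$, $z=z_0$ in its interior. Along it, $dP/d\tau=-a_0^2/2$. So $P$ is continuous near the endpoint for $\tau\le\tau_2$, and
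$$
P(\tau_2,\theta_0+a_0\tau_2,z_0)=P_1(\theta_0)-\tfrac12\tau_2a_0^2.\tag{4.12}
$$

**The contradiction.** Apply Lemma 4.1 once more, for a short time, with $\tilde a(0)=a_1$ and
$$
\Gamma=\theta_0-d_0-1+(1+\|a_1\|_{L^\infty})\tau .
$$
It shows that $P$ is continuous up to $\tau=0$ near $(\theta_0-d_0,z_0)$, with value $P_1(\theta_0-d_0)$ at that point.

The segment from this point to the endpoint in (4.12) has slope $c_0=a_0+d_0/\tau_2$. Integrate (4.10) over a thin tube around the segment, and shrink the tube. By continuity at both ends,
$$
P_1(\theta_0)-\tfrac12\tau_2a_0^2\ge P_1(\theta_0-d_0)-\tfrac12\tau_2\Big(a_0+\frac{d_0}{\tau_2}\Big)^2 .
$$
This contradicts (4.11). Hence (4.1) is impossible, and Theorem 1.1 is proved. ∎

## 5. Perturbations of arbitrary size

We prove Theorem 1.2. The argument adapts the plane averages of [Si, Ra], and the conclusion is in the spirit of John's theorem [Jo] for quasilinear wave equations.

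Assume that $T^*=\infty$ and that the data are supported in $B_R$, or in $\{|y|\le R\}$ on the cylinder. Define
$$
G_\pm(t,\zeta)=\int_{\pm y>t+\zeta}(r\pm m_2)\,dx\,dy,\qquad N(t,y)=\int(\varrho u_2^2+\Pi)\,dx .
$$
By (1.5), $\partial_tG_\pm=N(t,\pm(t+\zeta))\ge0$.

**Step 1: $G_\pm\le0$.** By reflection, it suffices to treat $G_+$. Suppose that $G_+(t_0,\zeta_0)>0$. Let $g\ge0$ be a narrow bump at $\zeta_0$ plus a small positive multiple of $(\zeta-\zeta_0+1)_+$, chosen so that $J=\int gG_+\,d\zeta$ is positive at $t_0$. Its primitive $g_1=\int_{-\infty}^\zeta g$ satisfies $g_1\lesssim g$ for $\zeta\le R$. Moreover,
$$
J=\int g_1(y-t)(r+m_2),\qquad \dot J=\int g(y-t)(\varrho u_2^2+\Pi).
$$

The part of the support of $U$ in the strip $\zeta_0-1\le y-t\le R$ has area $O(\langle t\rangle)$. On the cylinder this is clear. On $\mathbb R^2$, the bound (1.7) with $(k,\eta)=(-1,0)$ and $(1,2t)$ gives $|x-t^2/2|\lesssim\langle t\rangle$ there.

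By (1.6) and Jensen's inequality,
$$
\dot J\gtrsim\langle t\rangle^{-1}\min(J^2,J^{1/\vartheta}).
$$
So $J$ becomes infinite in finite time, a contradiction.

**Step 2: rigidity.** For $\zeta\le-R$ we have $G_\pm(0,\zeta)=\int r\pm\int m_2$, evaluated at $t=0$. Both numbers are nonpositive and their sum is nonnegative, so both vanish. Since $G_\pm$ is nondecreasing in $t$ and nonpositive, it vanishes for all $t$ when $\zeta\le-R$.

Thus $N(t,y)=0$ whenever $y\le t-R$ or $-y\le t-R$. For $t\ge R$ this covers every $y$, so $r=u_2=0$. The equations then give $\partial_xu_1=\partial_tu_1=0$. By backward uniqueness, the solution equals this shear flow for all time. ∎

## Appendix

### Commutator estimate

**Lemma A.1.** *For $0\le t\le T$,*
$$
\|b\nabla_L(\mathbf af)-\nabla_L(\mathbf a\,bf)\|_{L^2}\lesssim T\|\mathbf a\|_{H^3}\|bf\|_{L^2}.
$$

*Proof.* Primes denote evaluation at a second frequency $(k',\eta')$. Put $\Delta=\langle|(k-k',\eta-\eta')|\rangle$. Then
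$$
|\lambda-\lambda'|\le\Delta,\qquad |\xi-\xi'|+|\omega-\omega'|\lesssim T\Delta .
$$
We have $\|\Delta\hat{\mathbf a}\|_{L^1}\lesssim\|\mathbf a\|_{H^3}$. By Young's inequality, it is therefore enough to prove
$$
|b-b'|\,|\xi|\lesssim T\Delta\,b' .
$$
Let $C_1$ be a large constant.

Suppose first that $\omega'\ge C_1T\Delta$. By (2.3), $\lambda'\gtrsim C_1\Delta$. So $\omega\approx\omega'$ and $\lambda\approx\lambda'$, and
$$
|b-b'|\lesssim b'\Big(\frac\Delta{\lambda'}+\frac{T\Delta}{\omega'}\Big)\lesssim b'\,\frac{T\Delta}{\omega'} .
$$
This gives the bound, since $|\xi|\le\omega$.

Suppose next that $\omega'<C_1T\Delta$. Then $|\xi|\le\omega\lesssim T\Delta$, which handles the term $b'|\xi|$. For the other term,
$$
b^2|\xi|^2\le T\lambda\omega\lesssim T^2\Delta(\lambda'+\Delta).
$$
If $\omega'\le1$, then $\lambda'\lesssim1$. If $\omega'\ge1$, then $\lambda'\approx b'^2\omega'/T\lesssim\Delta b'^2$. Since $b'\gtrsim1$, in both cases $b|\xi|\lesssim T\Delta b'$. ∎

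## References

[ADM] P. Antonelli, M. Dolce, P. Marcati, Linear stability analysis of the homogeneous Couette flow in a 2D isentropic compressible fluid, *Ann. PDE* 7 (2021).

[Al1] S. Alinhac, Temps de vie des solutions régulières des équations d'Euler compressibles axisymétriques en dimension deux, *Invent. Math.* 111 (1993).

[Al2] S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, *Invent. Math.* 145 (2001).

[BM] J. Bedrossian, N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, *Publ. Math. IHÉS* 122 (2015).

[BSV] T. Buckmaster, S. Shkoller, V. Vicol, Shock formation and vorticity creation for 3D Euler, *Comm. Pure Appl. Math.* 76 (2023).

[Ch] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, EMS, 2007.

[CTBM] G. Chagelishvili, A. Tevzadze, G. Bodo, S. Moiseev, Linear mechanism of wave emergence from vortices in smooth shear flows, *Phys. Rev. Lett.* 79 (1997).

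[GR] J. Goodman, R. Rafikov, Planetary torques as the viscosity of protoplanetary disks, *Astrophys. J.* 552 (2001).

[HLX] F. Huang, R. Li, L. Xu, Nonlinear stability threshold for compressible Couette flow.

[HP] T. Heinemann, J. Papaloizou, A weakly non-linear theory for spiral density waves excited by accretion disc turbulence, *Mon. Not. R. Astron. Soc.* 419 (2012).

[IJ] A. Ionescu, H. Jia, Inviscid damping near the Couette flow in a channel, *Comm. Math. Phys.* 374 (2020).

[Jo] F. John, Blow-up for quasi-linear wave equations in three space dimensions, *Comm. Pure Appl. Math.* 34 (1981).

[LS] J. Luk, J. Speck, Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity, *Invent. Math.* 214 (2018).

[LWXZ] R. Li, F. Wang, L. Xu, Z. Zhang, Nonlinear stability threshold for 3D compressible Couette flow, arXiv:2605.07538.

[LWZ] M. Li, C. Wang, Z. Zhang, Nonlinear stability of 2-D Couette flow for the compressible Navier–Stokes equations at high Reynolds number, preprint.

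[LZZ] Z. Li, J. Zhang, L. Zhao, Linear stability and inviscid damping of monotone shear flows for 2D compressible Euler equations, arXiv:2608.27018.

[Ma] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[Ol] F. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[Ra] M. Rammaha, Formation of singularities in compressible fluids in two-space dimensions, *Proc. Amer. Math. Soc.* 107 (1989).

[Si] T. Sideris, Formation of singularities in three-dimensional compressible fluids, *Comm. Math. Phys.* 101 (1985).

[Y] Y. Yao, Stability of 3D stratified plane Couette flow: a new lift-up mechanism and potential vorticity, arXiv:2609.33960.
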